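\documentclass[a4paper,UKenglish]{lipics-v2021}
\hideLIPIcs
\nolinenumbers

\newcommand{\bits}{\{0,1\}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\Zr}{\mathbb{Z}_r}
\newcommand{\Ex}{\mathop{\mathbb{E}}}
\newcommand{\Unsat}{\mathsf{UNSAT}}
\newcommand{\kUnsat}{k\text{-}\mathsf{UNSAT}_n}
\newcommand{\OV}{\mathsf{OV}}
\newcommand{\lOV}{\ell\text{-}\mathsf{OV}}
\newcommand{\lInt}{\ell\text{-}\mathsf{Int}_{N,d}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{The Strong Exponential Time Hypothesis Holds for Monotone Circuits}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{CC-BY}
\ccsdesc{Theory of computation~Circuit complexity}
\keywords{Monotone circuits, SETH, Orthogonal Vectors}

\begin{document}
\maketitle

\begin{abstract}
The Strong Exponential Time Hypothesis (SETH) asserts that for every
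$\varepsilon>0$ there is a $k$ for which satisfiability of $k$-CNF formulas on
$n$ variables cannot be decided in time $2^{(1-\varepsilon)n}$.
Unsatisfiability is a monotone function of the set of clauses, so the
hypothesis has a natural monotone version. We prove this version
unconditionally, and determine the savings over exhaustive search up to a
factor $O(\log^2 k)$.
\begin{itemize}
\item Monotone circuits, and even monotone real circuits, need
$2^{(1-O(\log^2 k/k))n}$ gates to decide whether a $k$-CNF is unsatisfiable.
For constant $k$ this holds already when the clauses come from a fixed family
of $O(n)$ candidates.
\item Monotone circuits can nevertheless beat exhaustive search: for every
constant $k$, size $2^{(1-\Omega(1/k))n}$ suffices.
\item For $cn$ candidate clauses of arbitrary width, the best savings lie
between $\Omega(1/\log c)$ and $O((\log\log c)^2/\log c)$. As a corollary, the
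monotone Orthogonal Vectors conjecture holds in logarithmic dimension for any
constant number of lists.
\end{itemize}
\end{abstract}

\section{Introduction}

\noindent\textbf{Motivation.}
The $k$-SAT problem asks whether a CNF formula on $n$ variables, with at most
$k$ literals per clause, has a satisfying assignment. Exhaustive search tries
$2^n$ assignments. The classical algorithms~\cite{PPZ,Schoning} take time
$2^{(1-s)n}$, where the \emph{savings} $s$ are of order $1/k$. The following
hypothesis of Impagliazzo and Paturi~\cite{IP} says that the savings must tend
to zero.

\begin{conjecture}[SETH]\label{conj:seth}
For each $\varepsilon>0$ there is a $k$ such that $k$-SAT has no algorithm with
running time $O(2^{(1-\varepsilon)n})$.
\end{conjecture}

Much of its influence comes from a reduction of Williams~\cite{Williams} to
Orthogonal Vectors. In the problem $\lOV$ we are given $\ell$ lists of $N$
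vectors from $\bits^d$, and must decide whether one can pick a vector from each
list so that their coordinatewise product is zero. SETH implies the following.

\begin{conjecture}[$\lOV$ conjecture]\label{conj:ov}
For each $\ell\ge2$ and $\varepsilon>0$ there is a $c$ such that $\lOV$ in
dimension $c\log N$ has no algorithm with running time
$O(N^{\ell-\varepsilon})$.
\end{conjecture}

A line of work begun by Kane and Williams~\cite{KW} proves forms of
Conjecture~\ref{conj:ov} in concrete models. Choudhury, Limaye, Sreenivasaiah
and Srinivasan~\cite{CLSS} proved it for monotone circuits when $\ell=2$. For
larger $\ell$ they obtained the monotone bound in dimension
$\exp((\log N)^{1/2+o(1)})$. They motivate such results in part as steps
towards SETH. This raises the question of whether SETH itself can be proved for
monotone circuits.

The question has since gained a second motivation. In October 2026, algorithms
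solving $k$-SAT in time $2^{o(n)}$ for every fixed $k$ were
announced~\cite{OpenAI,Claude}, refuting Conjecture~\ref{conj:seth}.
Conjecture~\ref{conj:ov} remains open, as does the version of SETH for CNFs of
unbounded width (see~\cite{Chukhin,MIT}). One would now like to know which
kinds of computation are still bound by exhaustive search. None of our proofs
depends on these algorithms.

\medskip\noindent\textbf{Results.}
We use the standard monotone encoding of satisfiability (see~\cite{GKRS,CO}).

\begin{definition}[$\Unsat_\mcC$]
Let $\mcC$ be a family of clauses over $n$ variables. The function
$\Unsat_\mcC$ has an input bit $X_C$ for each $C\in\mcC$. Its input is read as
the formula $F=\{C:X_C=1\}$, and its value is $1$ if and only if $F$ is
unsatisfiable. When $\mcC$ consists of all clauses of width at most $k$, we
write $\kUnsat$.
\end{definition}

\noindent\textbf{Monotone lower bounds for $k$-SAT.}
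Our main result is the monotone version of Conjecture~\ref{conj:seth}. It
applies also to monotone \emph{real} circuits~\cite{Pudlak}, whose gates are
arbitrary non-decreasing functions of two real numbers. This model includes,
for example, dynamic programs built from $\min$, $\max$ and $+$.

\begin{theorem}\label{thm:main}
There is a constant $k_0$ such that for all $k_0\le k\le n$ there is a family
$\mcC$ of at most $2^kn$ clauses of width at most $k$ over $n$ variables for
which every monotone real circuit computing $\Unsat_\mcC$ has size at least
\[
2^{\left(1-O\left(\frac{\log^2k}{k}\right)\right)n}.
\]
In particular, the same bound holds for $\kUnsat$.
\end{theorem}

For constant $k$, the lower bounds we know of in the literature come from
lifting theorems and have the form $2^{n^\delta}$ with
$\delta<1$~\cite{GGKS,GKRS,LMMPZ}. By the algorithms of~\cite{OpenAI,Claude},
$\kUnsat$ has general circuits of size $2^{o(n)}$. So forbidding negations
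raises the exponent from $o(n)$ to nearly $n$.

\medskip\noindent\textbf{Circuit constructions.}
The classical algorithms branch on the clauses they are given, and it is not
evident that a monotone circuit can obtain any savings at all. We show that it
can. Thus the savings in Theorem~\ref{thm:main} are optimal up to the factor
$O(\log^2k)$.

\begin{theorem}\label{thm:upper}
Let $\mcC$ be a family of $M$ clauses over $n$ variables.
\begin{enumerate}
\item If all clauses have width at most $k$, then $\Unsat_\mcC$ has a monotone
circuit of size $2^{(1-1/(140k))n}\,(M+n)^{O(1)}$.
\item If $M\le cn$ with $c\ge2$, then for clauses of any width $\Unsat_\mcC$
has a monotone circuit of size $2^{(1-\Omega(1/\log c))n}\,(M+n)^{O(1)}$.
\end{enumerate}
\end{theorem}

\noindent\textbf{CNF-SAT and Orthogonal Vectors.}
Taking $k=\lfloor\log c\rfloor$ in Theorem~\ref{thm:main} nearly matches the
second construction.

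\begin{corollary}\label{cor:cnf}
For $2^{k_0}\le c\le2^n$ there is a family $\mcC$ of at most $cn$ clauses such
that monotone real circuits for $\Unsat_\mcC$ have size at least
$2^{(1-O((\log\log c)^2/\log c))n}$. In particular, some family of at most
$n^2$ clauses requires size $2^{n-o(n)}$.
\end{corollary}

Let $\lInt$ be the negation of $\lOV$, which is a monotone function. Since
Theorem~\ref{thm:main} holds for sparse families, Williams's reduction gives
logarithmic dimension for every number of lists.

\begin{corollary}\label{cor:ov}
For each $\ell\ge2$ and $\varepsilon>0$ there is a $c$ such that, for all large
$N$ and all $d\ge c\log N$, monotone real circuits for $\lInt$ have size at
least $N^{\ell-\varepsilon}$.
\end{corollary}

For $\ell=2$ and Boolean circuits this is the theorem of~\cite{CLSS}, whose
direct proof gives a better dependence of $c$ on $\varepsilon$.

\subsection{Techniques}\label{sec:techniques}

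\noindent\textbf{SETH for monotone circuits.}
We cover the variables by $m\approx(n/k)\log k$ overlapping groups and hash
each group to an alphabet of size $k^{O(1)}$. Each hash value receives a random
sign, and the hard formula says that these signs satisfy a Tseitin
contradiction. The outline of the argument is familiar from Razborov's
approximation method~\cite{Razborov} and from dag-like lifting~\cite{GGKS}. At
each gate we discard a few assignments and describe the others by narrow
partial assignments. We then follow a locally consistent partial assignment
from the output to an input.

The obstacle is that the groups have constant size. A random hash then behaves
badly on a constant fraction of them, so we cannot ask for good behaviour on
all groups at once. Our replacement is Lemma~\ref{lem:subcube}: the image of an
\emph{arbitrary} set of assignments is, apart from points with few preimages, a
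union of subcubes that fix only a small fraction of the coordinates. The
subcubes may depend on the hash, and they absorb the groups on which it is bad.
The proof eliminates one coordinate at a time, in the spirit of the
Sauer--Shelah lemma~\cite{Sauer}. As in the fragment argument of Park and
Pham~\cite{ParkPham}, the exceptional coordinates are chosen after the
randomness is seen. Lemma~\ref{lem:errors} then shows that the
\emph{discarded} assignments can be chosen before the hash. This is what allows
an induction over a circuit of unbounded depth.

The signs are chosen last. Lemma~\ref{lem:signs} shows that a locally
consistent subcube is unlikely to be covered by inconsistent ones. It uses the
pseudo-expectation of Grigoriev~\cite{Grigoriev} and
Schoenebeck~\cite{Schoenebeck}, together with a bound on correlations with
high-degree characters, as in the pattern matrix method~\cite{Sherstov}.

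\medskip\noindent\textbf{Upper bounds.}
By the switching lemma, most restrictions of an unsatisfiable $k$-CNF are easy
to refute. This is the basis of the algorithm of~\cite{IMP}. A monotone circuit
cannot test which restrictions are hard. Instead we hash them into buckets, and
show that a bucket with a single hard restriction can be refuted monotonically
for the price of one exhaustive search. See Section~\ref{sec:upper}.

\subsection{Other related work}

\noindent\textbf{Other concrete models.}
SETH is known to hold for tree-like resolution~\cite{PI} and for regular
resolution~\cite{BI}. Those results concern refutations of a single formula,
whereas a circuit has to handle all formulas, and we prove nothing about
resolution. For constant-depth circuits, lower bounds for $\lOV$ are given
in~\cite{CLSS,Lin,Chukhin}.

\medskip\noindent\textbf{Bounds in terms of the input length.}
Cavalar, Kumar and Rossman~\cite{CKR} proved a monotone lower bound of
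$2^{M^{1/2-o(1)}}$ for an explicit function of $M$ bits. A bound of
$2^{\Omega(M/\log M)}$ was derived in~\cite{CKMS} from a hypothesis about
co-nondeterministic algorithms for $k$-SAT. Our method gives $2^{\Omega(M)}$ as
a by-product (Corollary~\ref{cor:linear}).

\section{Preliminaries}

Logarithms are to base $2$, and all hidden constants are absolute. For
$x\in\bits^n$ and $S\subseteq[n]$, we write $x_S$ for the restriction of $x$
to $S$.

A \emph{monotone real circuit} has leaves labelled by input bits or constants.
Each gate applies a function $\mathbb{R}^2\to\mathbb{R}$, non-decreasing in
both arguments, to two earlier nodes. The output must lie in $\bits$, and the
size is the number of gates. A \emph{monotone circuit} is the special case with
only $\wedge$ and $\vee$ gates. We write $g(F)$ for the value of node $g$ on
input $F$.

A \emph{subcube} $Q\subseteq\Sigma^m$ is obtained by fixing the coordinates in
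a set $\fix(Q)\subseteq[m]$ and leaving the others free. For a set $T$ of
vertices of a graph, $\partial T$ is the set of edges with exactly one endpoint
in $T$. We use three standard results.

\begin{lemma}[Expanders~\cite{Bollobas,Alon}]\label{lem:expander}
There is a constant $0<\eta\le1$ such that for every large even $\nu$ there is
a simple $3$-regular graph on $\nu$ vertices with $|\partial T|\ge\eta|T|$
whenever $|T|\le\nu/2$. It can be constructed in polynomial time.
\end{lemma}

\begin{lemma}[{Hypercontractivity~\cite[Theorem 9.21]{ODonnell}}]\label{lem:hyper}
If $Y$ is a multilinear polynomial of degree at most $d$ in independent uniform
signs, and $p\ge2$, then $\|Y\|_p\le(p-1)^{d/2}\|Y\|_2$.
\end{lemma}

\begin{lemma}[Negative association~\cite{DR}]\label{lem:na}
Throw finitely many balls independently into bins, and let $B_1,\dots,B_t$ be
disjoint sets of bins. Let $\mcE_j$ be an increasing event in the indicators
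``ball $y$ lands in bin $\beta$'' with $\beta\in B_j$. Then
$\Pr[\text{no $\mcE_j$ occurs}]\le\prod_j\Pr[\neg\mcE_j]$.
\end{lemma}

\section{Lower bounds via covering families}\label{sec:covering}

All our lower bounds come from one theorem, for which we need a definition.
Let $m$ be a multiple of $3$ that exceeds a sufficiently large absolute
constant. Fix a graph from Lemma~\ref{lem:expander} with $\nu=2m/3$ vertices
and identify its edge set with $[m]$. Put
\[
\gamma=\eta/25,\qquad w=\gamma m .
\]

\begin{definition}\label{def:cover}
Nonempty sets $G_1,\dots,G_m\subseteq[n]$, called \emph{groups}, form a
\emph{$(b,u)$-covering family} if:
\begin{enumerate}
\item each group has at most $b$ elements;
\item any $w/4$ or more groups together contain all but at most $u$ elements
of $[n]$;
\item the sets $V_v=\bigcup_{i\in\partial\{v\}}G_i$, one for each vertex $v$,
are distinct.
\end{enumerate}
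The \emph{clauses of the family} are the clauses $C_{v,\tau}$, for vertices $v$
and $\tau\in\bits^{V_v}$, where $C_{v,\tau}$ is falsified exactly by the
assignments $z$ with $z_{V_v}=\tau$.
\end{definition}

There are at most $2^{3b}m$ such clauses, each of width at most $3b$.

\begin{theorem}\label{thm:cover}
Let $\mcC$ be the set of clauses of a $(b,u)$-covering family, and let
$\lambda=b+n/m+2$. Every monotone real circuit for $\Unsat_\mcC$ has size at
least $2^{n-u}\lambda^{-O(m)}$.
\end{theorem}

We first derive its consequences. The proof is in Section~\ref{sec:proof}.

\paragraph*{Lower bound for $k$-SAT.}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b=\lfloor k/3\rfloor$ and $m=3\lceil c_0(n/k)\log k\rceil$ for a large
constant $c_0$. If $k_0$ is large enough, then $m$ is large enough for
Theorem~\ref{thm:cover}, and $m\le n/2$. Let $G_i$ consist of $i$ together with
$b-1$ independent uniform samples from $[n]\setminus[m]$. Then
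$V_v\cap[m]=\partial\{v\}$, so the sets $V_v$ are distinct.

Fix a collection of at least $w/4$ groups and a set of $m$ elements of
$[n]\setminus[m]$. The probability that these groups all miss this set is at
most $(1-m/n)^{(b-1)w/4}$. There are at most $2^m(\mathrm{e}n/m)^m\le
(2\mathrm{e}k)^m$ choices of the collection and the set. So the probability
that some collection misses some set is at most
\[
\exp\left(m\ln(2\mathrm{e}k)-\frac{\gamma(b-1)m^2}{4n}\right),
\]
which is less than $1$ when $c_0$ is large. Hence a $(b,2m)$-covering family
exists. It has at most $2^kn$ clauses, of width at most $k$, and
$\lambda=O(k)$. Theorem~\ref{thm:cover} gives the bound
$2^{n-O(m\log k)}=2^{(1-O(\log^2k/k))n}$. Finally, $\Unsat_\mcC$ is obtained
from $\kUnsat$ by setting some inputs to $0$.
\end{proof}

\paragraph*{Lower bound for Orthogonal Vectors.}
\begin{proof}[Proof of Corollary~\ref{cor:ov}]
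Choose $k$ so that the savings in Theorem~\ref{thm:main} are at most
$\varepsilon/(2\ell)$. Put $c=2^k\ell$ and $n=\ell\lfloor\log N\rfloor$, and
take the family $\mcC$ from that theorem. Then $|\mcC|\le c\log N\le d$.

Split the variables into $\ell$ equal parts. For each assignment $\alpha$ to
the $j$th part, put a vector in the $j$th list. Its coordinate $C\in\mcC$ is
$0$ if $\alpha$ satisfies $C$, and is $X_C$ otherwise. Pad the vectors with
zeros and the lists with repetitions. The vectors of
$\alpha_1,\dots,\alpha_\ell$ share a $1$ exactly when the combined assignment
falsifies a clause of the input formula. So $\Unsat_\mcC$ is a monotone
projection of $\lInt$, which therefore needs size at least
$(N/2)^{\ell-\varepsilon/2}\ge N^{\ell-\varepsilon}$ for large $N$.
\end{proof}

\paragraph*{Lower bound in terms of the input length.}
\begin{corollary}\label{cor:linear}
There are polynomial-time constructible families $\mcC$, of unbounded size, for
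which monotone real circuits for $\Unsat_\mcC$ have size $2^{\Omega(|\mcC|)}$.
\end{corollary}
\begin{proof}
Take $m$ disjoint groups of size $b$, so that $n=bm$ and $u=n-\gamma n/4$.
Theorem~\ref{thm:cover} gives $2^{\gamma bm/4}(2b+2)^{-O(m)}$. For a large
constant $b$ this is $2^{\Omega(m)}$, while $|\mcC|=O(m)$.
\end{proof}

\begin{remark}[The remaining gap]
We do not determine the savings exactly. One factor $\log k$ is lost because
each variable lies in about $\log k$ groups. Another is lost because
Theorem~\ref{thm:cover} spends $O(\log k)$ bits per group. Whether the monotone
savings are $\Theta(1/k)$ remains open.
\end{remark}

\section{Monotone version of SETH}\label{sec:proof}

This section proves Theorem~\ref{thm:cover}. Fix the covering family and its
clause set $\mcC$. Note that $\lambda\ge3$, $b\le\lambda$ and $n\le\lambda m$.

\subsubsection*{The $0$-inputs and $1$-inputs}

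For $z\in\bits^n$, let $F_z$ be the set of all clauses of $\mcC$ that $z$
satisfies. These are our $0$-inputs.

Give one vertex of the graph the charge $\chi_v=-1$, and all others the charge
$\chi_v=1$. A $1$-input is determined by an integer $q$, \emph{hash functions}
$h_i:\bits^{G_i}\to[q]$ and \emph{signs} $\pi_i:[q]\to\{\pm1\}$, for $i\in[m]$.
Write $h(z)=(h_i(z_{G_i}))_i$ and $\pi(a)=(\pi_i(a_i))_i$. Define
\[
F^*=\Big\{C_{v,\tau}\;:\;\prod_{i\in\partial\{v\}}\pi_i\big(h_i(\tau_{G_i})\big)
\ne\chi_v\Big\}.
\]
If $z$ satisfied $F^*$, then $\alpha=\pi(h(z))$ would satisfy
$\prod_{i\in\partial\{v\}}\alpha_i=\chi_v$ for every $v$. Multiplying these
equations gives $1=-1$. So $F^*$ is unsatisfiable.

\medskip\noindent\textbf{Proof Outline.}
Call a subcube \emph{narrow} if it fixes at most $w$ coordinates. For each node
$g$ and each assignment $z$ that we have not discarded, we find a narrow
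subcube $Q_{g,z}\subseteq[q]^m$ containing $h(z)$. These subcubes are our
approximators. We show by induction that if the signs of the fixed coordinates
of $Q_{g,z}$ are locally consistent, then $g(F^*)\le g(F_z)$. At the output
this is absurd, so every assignment must be discarded at some gate. As a gate
discards at most $2^u\lambda^{O(m)}$ assignments, the theorem follows.

\subsubsection*{Constructing the approximators}

\begin{lemma}\label{lem:subcube}
For each integer $r\ge2$ there is a number $\Lambda\le2^u(\lambda r)^{O(m)}$
with the following property. Let $H_i:\bits^{G_i}\to\Zr$, for $i\in[m]$, be
independent uniformly random functions, and let $H(x)=(H_i(x_{G_i}))_i$. For
every $A\subseteq\bits^n$, with probability at least $1-2^{-2n}$, each
$a\in\Zr^m$ with $|A\cap H^{-1}(a)|>\Lambda$ lies in a narrow subcube contained
in $H(A)$.
\end{lemma}

\begin{proof}
Set
\[
\rho=\lambda r,\qquad L=\lceil8\rho^2/\gamma\rceil,\qquad
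L'=L\,(32\rho)^{4/\gamma},\qquad \Lambda=2^u(4bL')^m .
\]

\textbf{Splitting the hash.}
A \emph{plan} chooses a nonempty initial segment $S_i$ of each group $G_i$.
There are at most $\lambda^m$ plans. For a plan, put $P_0=\emptyset$ and
$P_i=S_1\cup\dots\cup S_i$.

For each plan, draw auxiliary uniformly random functions
$K_i:\bits^{S_i}\to\Zr$, independently of each other and of $H$. Define
$R_i:\bits^{G_i}\to\Zr$ by $R_i(y)=H_i(y)-K_i(y_{S_i})$. For a fixed plan, the
$2m$ functions $K_i,R_i$ are independent and uniform, and $H(x)=K(x)+R(x)$ in
the obvious notation. We also apply $K_i$ to assignments to $P_i$, by
restricting them to $S_i$.

\textbf{Eliminating coordinates.}
Fix a plan, vectors $\kappa,\theta\in\Zr^m$, and $T\subseteq[m]$. We define
sets $A_i\subseteq\bits^{P_i}$ for $i=m,\dots,0$. Start with
\[
A_m=\{x_{P_m}:x\in A,\ R(x)=\theta\}.
\]
For $y\in\bits^{P_{i-1}}$, let $\Phi_i(y)$ be the set of extensions of $y$ that
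lie in $A_i$, and put
\[
A_{i-1}=\begin{cases}
\{y:\kappa_i\in K_i(\Phi_i(y))\}&\text{if }i\in T,\\
\{y:K_i(\Phi_i(y))=\Zr\}&\text{if }i\notin T.
\end{cases}
\]
Note that $A_i$ and $\Phi_i$ depend on $T$ only through
$T\cap\{i+1,\dots,m\}$. They depend on the random functions only through $R$
and $K_{i+1},\dots,K_m$. We claim that
\begin{equation}\label{eq:cube}
A_0\ne\emptyset\quad\Longrightarrow\quad
\{a'\in\Zr^m:a'_T=(\kappa+\theta)_T\}\subseteq H(A).
\end{equation}
Indeed, given such an $a'$, start from the empty assignment. For $i=1,\dots,m$,
extend it to an element of $A_i$ on which $K_i$ equals $a'_i-\theta_i$. The
result extends to some $x\in A$ with $R(x)=\theta$, and then $H(x)=a'$.

\textbf{Faults.}
Fix also $x\in\bits^n$. Call $i$ a \emph{fault} if
$|\Phi_i(x_{P_{i-1}})|\ge L$ but $K_i(\Phi_i(x_{P_{i-1}}))\ne\Zr$. Reveal $R$
and then $K_m,\dots,K_1$ in this order. The set $\Phi_i(x_{P_{i-1}})$ is known
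before $K_i$ is revealed, and its elements have distinct restrictions to $S_i$.
So, whatever has been revealed earlier, $i$ is a fault with probability at most
$r(1-1/r)^L\le r\mathrm{e}^{-L/r}<1$. Hence there are $w/2$ or more faults with
probability at most $2^m(r\mathrm{e}^{-L/r})^{w/2}$.

Take a union bound over the at most $\lambda^mr^{2m}2^m2^n$ choices of the
plan, $\kappa$, $\theta$, $T$ and $x$. The total is at most $2^{-2n}$, because
\[
\ln\big(2^{3n}\lambda^mr^{2m}4^mr^{w/2}\big)\le m(4\lambda+3r+2)\le4\rho m
\le\frac{wL}{2r}.
\]
From now on, assume that every choice has fewer than $w/2$ faults. The rest of
the proof is deterministic. Let $X=A\cap H^{-1}(a)$ have more than $\Lambda$
elements, and let $\mu$ be the uniform distribution on $X$.

\textbf{Choosing a plan.}
Read a point $x\in X$ in $m$ stages. In stage $i$, read its bits on $G_i$ in
increasing order, including any that were read before. Stop as soon as the bits
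read in this stage have $\mu$-probability at most $1/L'$, conditioned on all
bits read in earlier stages. If this happens, call $i$ \emph{active} for $x$.
Otherwise all of $G_i$ is read, and $i$ is \emph{inactive}. The segments read
form a plan.

Given the earlier stages, the outcome of stage $i$ is a string of length at
most $b$ whose longest proper prefix has conditional probability above $1/L'$.
There are at most $2bL'$ such strings. So the whole process has at most
$(2bL')^m$ outcomes. An outcome with $w/4$ or more inactive indices determines
all but $u$ bits of $x$, by Definition~\ref{def:cover}. Such outcomes account
for at most $2^u(2bL')^m<|X|/2$ points.

Among the other points, take the most popular combination of a plan, a set of
active indices, and a value $\kappa$ of $K(x)$ for that plan. This gives
$Z_0\subseteq X$ with $\mu(Z_0)\ge\frac12(2\rho)^{-m}$. Fix this plan, and put
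$\theta=a-\kappa$. Every $x\in Z_0$ has $K(x)=\kappa$ and $R(x)=\theta$.

\textbf{Choosing the fixed coordinates.}
For $x\in Z_0$, build a set $T(x)$ by deciding membership for $i=m,\dots,1$:
include $i$ if and only if $K_i(\Phi_i(x_{P_{i-1}}))\ne\Zr$. This is well
defined, since $\Phi_i$ depends only on the earlier decisions. With $T=T(x)$,
downward induction on $i$ gives $x_{P_i}\in A_i$ for all $i$. For $i=m$ this
holds because $R(x)=\theta$, and the inductive step uses $K(x)=\kappa$.

Let $T$ be the most popular value of $T(x)$, and let
$Z=\{x\in Z_0:T(x)=T\}$. Then $\mu(Z)\ge(8\rho)^{-m}$. For this $T$ we have
$A_0\ne\emptyset$, so by~\eqref{eq:cube} it remains to show that $|T|\le w$.

Call $i$ \emph{thin} for $x\in Z$ if $x_{P_{i-1}}$ has fewer than $L$
extensions in $\{x'_{P_i}:x'\in Z\}$. If $i$ is active, each of these
extensions has conditional $\mu$-probability at most $1/L'$. Reveal a sample of
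$\mu$ along $P_1,P_2,\dots$. It follows that, for any set $I$ of active
indices, the points of $Z$ for which all $i\in I$ are thin have measure at most
$(L/L')^{|I|}$. So the points of $Z$ with $w/4$ or more thin active indices
have measure at most
\[
2^m(L/L')^{w/4}=(16\rho)^{-m}<\mu(Z).
\]
Pick $x\in Z$ with fewer than $w/4$ thin active indices. All points $x'\in Z$
satisfy $x'_{P_i}\in A_i$. So if $i\in T$ is not thin for $x$, then
$|\Phi_i(x_{P_{i-1}})|\ge L$, and $i$ is a fault. Thus every $i\in T$ is
inactive, or active and thin, or a fault. Therefore $|T|<w/4+w/4+w/2=w$.
\end{proof}

\subsubsection*{Error bounds}

We next choose the assignments to discard. It is essential that the set $E$
below does not depend on $h$.

\begin{lemma}[Errors on $0$-inputs]\label{lem:errors}
Let $q,t\ge2$ be integers, $U\subseteq\bits^n$, and $\varphi:U\to\mathbb{R}$.
For $z\in U$ put $A_z=\{x\in U:\varphi(x)\le\varphi(z)\}$. There is a set
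$E\subseteq U$ with $|E|\le2^u(\lambda qt)^{O(m)}$ such that for every
$z\in U\setminus E$ and uniformly random hash functions $h$,
\[
\Pr_h\big[h(z)\text{ lies in a narrow subcube contained in }h(A_z)\big]
\ge1-2^{-tm}.
\]
\end{lemma}

\begin{proof}
Let $r=qt$, and identify $\Zr$ with $[t]\times[q]$ by any bijection. Take $H$
as in Lemma~\ref{lem:subcube}, and let $h_i$ be the second component of $H_i$.
Say that $z$ \emph{fails} if $H(z)$ lies in no narrow subcube contained in
$H(A_z)$. Let $\delta(z)$ be the probability that $z$ fails.

With probability at least $1-2^{-n}$, the conclusion of
Lemma~\ref{lem:subcube} holds for all the sets $A_z$. In that case each level
set $H^{-1}(a)$ contains at most $\Lambda$ failing points. To see this, take a
failing point $z$ in it with $\varphi(z)$ largest. All the failing points of
the level set lie in $A_z\cap H^{-1}(a)$, which has size at most $\Lambda$
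because $z$ fails. Hence $\sum_z\delta(z)\le r^m\Lambda+1$. Define
\[
E=\{z\in U:\delta(z)>2^{-m}\},\qquad\text{so that}\qquad
|E|\le2^m(r^m\Lambda+1).
\]

Fix $z\in U\setminus E$. Adding a constant to some $H_i$ does not change
whether $z$ fails. So the failure probability is still $\delta(z)$ after
conditioning on any value of $H(z)$.

For $a\in[q]^m$ and $j\in[t]$, let $\mcE_j(a)$ be the following event. There is
a narrow subcube $Q\subseteq[q]^m$ containing $a$ such that for each $a'\in Q$
some $x\in A_z$ satisfies, for every $i$,
\[
\big(x_{G_i}=z_{G_i}\text{ and }a'_i=a_i\big)\quad\text{or}\quad
\big(x_{G_i}\ne z_{G_i}\text{ and }H_i(x_{G_i})=(j,a'_i)\big).
\]
This event is independent of $H(z)$. If $H(z)=((j,a_i))_i$ and $z$ does not
fail, then $\mcE_j(a)$ holds. Therefore
$\Pr[\neg\mcE_j(a)]\le\delta(z)\le2^{-m}$.

View each pair $(i,y)$ with $y\in\bits^{G_i}\setminus\{z_{G_i}\}$ as a ball
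thrown into the bin $H_i(y)$. Then $\mcE_j(a)$ is an increasing event in the
indicators of the bins $\{j\}\times[q]$. By Lemma~\ref{lem:na}, with
probability at least $1-2^{-tm}$ one of $\mcE_1(a),\dots,\mcE_t(a)$ occurs.
This remains true after conditioning on $h(z)=a$. Finally, if $h(z)=a$ and
$\mcE_j(a)$ occurs, its subcube $Q$ is contained in $h(A_z)$.
\end{proof}

We now define local consistency. Suppose that $S=\partial T$ and $|S|\le4w$. By
expansion, the smaller side of this cut has at most $4w/\eta<\nu/4$ vertices.
Since the graph is connected, $S$ determines this side. Let $\sigma(S)$ be the
product of its charges. For all other $S\subseteq[m]$, put $\sigma(S)=0$. Then
$\sigma(\emptyset)=1$, $\sigma(\partial\{v\})=\chi_v$, and
\begin{equation}\label{eq:mult}
\sigma(S\sd S')=\sigma(S)\,\sigma(S')\qquad\text{if }\sigma(S)\ne0\text{ and }
|S'|,\,|S\sd S'|\le4w .
\end{equation}
Indeed, $S'$ is a cut if and only if $S\sd S'$ is. When both are cuts, the
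symmetric difference of the smaller sides of $S$ and $S'$ has fewer than
$\nu/2$ vertices, so it is the smaller side of $S\sd S'$.

For $\alpha\in\{\pm1\}^m$ write $\alpha^S=\prod_{i\in S}\alpha_i$. For
$|I|\le2w$, let $\mcG_I=\{S\subseteq I:\sigma(S)\ne0\}$. Say that $\alpha$ is
\emph{consistent on $I$} if $\alpha^S=\sigma(S)$ for all $S\in\mcG_I$. This
property passes to subsets of $I$. By~\eqref{eq:mult}, $\mcG_I$ is a group
under $\sd$, and $S\mapsto\sigma(S)\alpha^S$ is a character of it. Hence
\begin{equation}\label{eq:indicator}
\Ex_{S\in\mcG_I}\big[\sigma(S)\alpha^S\big]=
\begin{cases}1&\text{if $\alpha$ is consistent on $I$,}\\
0&\text{otherwise.}\end{cases}
\end{equation}
In particular, a uniform $\alpha$ is consistent on $I$ with probability
$1/|\mcG_I|\ge2^{-m}$.

Call a narrow subcube $Q\subseteq[q]^m$ \emph{good} if $\pi(a)$ is consistent
on $\fix(Q)$ for $a\in Q$. This does not depend on the choice of $a$. Call
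$\pi$ \emph{balanced} if each $\pi_i$ takes both signs equally often. Fix an
even integer constant $D$ with $D^{\gamma/2}\ge16$.

\begin{lemma}[Errors on $1$-inputs]\label{lem:signs}
Let $p\ge2$ be an integer and $q=Dp$. Let $Q\subseteq[q]^m$ be a narrow
subcube, and for each $a\in Q$ let $I(a)\subseteq[m]$ have size at most $2w$.
For uniformly random signs $\pi$, the following event has probability at most
$2^{2m-pm}$: $\pi$ is balanced, $Q$ is good, and there is no $a\in Q$ for which
$\pi(a)$ is consistent on $I(a)$.
\end{lemma}

\begin{proof}
Put $W(\alpha)=\sum_S\sigma(S)\alpha^S$, and for $|I|\le2w$ put
\[
W_I(\alpha)=W(\alpha)\Big(1-\Ex_{S\in\mcG_I}\big[\sigma(S)\alpha^S\big]\Big).
\]
By~\eqref{eq:indicator}, $W_I(\alpha)=W(\alpha)$ whenever $\alpha$ is
inconsistent on $I$. The Fourier coefficient of $W_I$ at $S'$ is
$\sigma(S')-\Ex_{S\in\mcG_I}[\sigma(S)\sigma(S\sd S')]$. It has absolute value
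at most $2$, and by~\eqref{eq:mult} it vanishes when $|S'|\le2w$.

For $|I|\le2w$ and $|S|>2w$, define
\[
Y_{I,S}=\Ex_{a\in Q}\Big[\mathbf{1}[I(a)=I]\prod_{i\in S\setminus\fix(Q)}
\pi_i(a_i)\Big].
\]
Suppose that the event in the statement occurs. Since $\pi$ is balanced, only
the sets $S\subseteq\fix(Q)$ contribute to $\Ex_{a\in Q}W(\pi(a))$. Since $Q$
is good, this average equals $|\mcG_{\fix(Q)}|\ge1$. On the other hand,
$W(\pi(a))=W_{I(a)}(\pi(a))$ for every $a\in Q$. Therefore
$1\le2\sum_{I,S}|Y_{I,S}|$. There are at most $4^m$ terms, so some
$|Y_{I,S}|$ is at least $8^{-m}$.

Each $Y_{I,S}$ is a homogeneous multilinear polynomial in the $qm$ independent
signs, of degree $d=|S\setminus\fix(Q)|>w$. It has at most $q^d$ nonzero
coefficients, each of size at most $q^{-d}$. So $\|Y_{I,S}\|_2\le q^{-d/2}$,
and Lemma~\ref{lem:hyper} gives
\[
\|Y_{I,S}\|_p\le(p/q)^{d/2}\le D^{-w/2}\le16^{-m}.
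\]
By Markov's inequality, $\Pr[|Y_{I,S}|\ge8^{-m}]\le2^{-pm}$. A union bound over
$I$ and $S$ finishes the proof.
\end{proof}

The two error bounds now give the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take $p=t=\lceil c_1\lambda\rceil$ and $q=Dp$, where the constant $c_1$ is
large enough that
\begin{equation}\label{eq:params}
p>2\lambda+2+\log(2q+2).
\end{equation}
Let $e_{\max}=2^u(\lambda qt)^{O(m)}=2^u\lambda^{O(m)}$ be the bound on $|E|$
in Lemma~\ref{lem:errors}. Suppose that a circuit with gates $g_1,\dots,g_s$,
in topological order, computes $\Unsat_\mcC$, and that $s\,e_{\max}<2^n$. In
particular $s<2^n$.

\textbf{Discarding assignments.}
Let $U_0=\bits^n$. For $j=1,\dots,s$, apply Lemma~\ref{lem:errors} with
$U=U_{j-1}$ and $\varphi(x)=g_j(F_x)$. Call the resulting set $E_j$, and let
$U_j=U_{j-1}\setminus E_j$. Since $s\,e_{\max}<2^n$, there is some
$z_0\in U_s$.

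\textbf{Choosing $h$.}
There are fewer than $2^{2n}$ pairs $(j,z)$ with $z\in U_j$, and $tm>2n$. So we
can fix $h$ such that each pair has a narrow subcube $Q_{g_j,z}$ with
\begin{equation}\label{eq:approx}
h(z)\in Q_{g_j,z}\subseteq h\big(\{x\in U_{j-1}:g_j(F_x)\le g_j(F_z)\}\big).
\end{equation}
For a leaf $g$ labelled by the bit of a clause $C_{v,\tau}$, and any $z$, let
$Q_{g,z}$ be the subcube through $h(z)$ that fixes the three coordinates in
$\partial\{v\}$. For a constant leaf, let $Q_{g,z}=[q]^m$.

Consider a pair $(j,z)$, and let $g',g''$ be the children of $g_j$. For each
$a\in Q_{g_j,z}$, use~\eqref{eq:approx} to choose $x_a\in U_{j-1}$ with
$h(x_a)=a$ and $g_j(F_{x_a})\le g_j(F_z)$. The subcubes $Q_{g',x_a}$ and
$Q_{g'',x_a}$ are defined, and both contain $a$. Put
\[
I(a)=\fix(Q_{g',x_a})\cup\fix(Q_{g'',x_a}),\qquad\text{so that }|I(a)|\le2w.
\]
None of these choices involves $\pi$.

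\textbf{Choosing $\pi$.}
A random $\pi$ is balanced with probability at least $(q+1)^{-m}$. Given this,
the signs of the fixed coordinates of any subcube are independent and uniform.
So, writing $g_{\mathrm{out}}$ for the output node, $Q_{g_{\mathrm{out}},z_0}$
is good with conditional probability at least $2^{-m}$. The event of
Lemma~\ref{lem:signs} occurs for some pair $(j,z)$ with probability at most
$2^{2n+2m-pm}$. By~\eqref{eq:params} this is less than $(2q+2)^{-m}$. We can
therefore fix a balanced $\pi$ for which $Q_{g_{\mathrm{out}},z_0}$ is good and
none of these events occurs. Let $F^*$ be the formula given by $h$ and $\pi$.

\textbf{Induction.}
We claim that whenever $Q_{g,z}$ is defined and good, $g(F^*)\le g(F_z)$. This
is trivial for constant leaves.
\begin{itemize}
\item \textbf{Case 1:} $g$ is the bit of a clause $C_{v,\tau}$. If $z$
satisfies this clause, then $g(F_z)=1$ and we are done. Otherwise
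$z_{V_v}=\tau$. Goodness gives
$\prod_{i\in\partial\{v\}}\pi_i(h_i(\tau_{G_i}))=\chi_v$, so
$C_{v,\tau}\notin F^*$ and $g(F^*)=0$.
\item \textbf{Case 2:} $g=g_j$ has children $g',g''$. By the choice of $\pi$,
there is an $a\in Q_{g,z}$ such that $\pi(a)$ is consistent on $I(a)$. Then
$Q_{g',x_a}$ and $Q_{g'',x_a}$ are both good. By induction,
$g'(F^*)\le g'(F_{x_a})$ and $g''(F^*)\le g''(F_{x_a})$. As the gate is
non-decreasing, $g(F^*)\le g(F_{x_a})\le g(F_z)$.
\end{itemize}
At the output we obtain
$1=g_{\mathrm{out}}(F^*)\le g_{\mathrm{out}}(F_{z_0})=0$, a contradiction.
Hence $s\ge2^n/e_{\max}$.
\end{proof}

\section{Monotone Upper Bounds for $\Unsat_\mcC$}\label{sec:upper}

We now prove Theorem~\ref{thm:upper}. We allow $\mcC$ to contain repeated or
empty clauses. The following is H{\aa}stad's switching lemma for canonical
decision trees, applied to the negation of $F$. Beame's bound for the failure
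probability is $(7kf/n)^t$.

\begin{lemma}[{\cite{Hastad}; \cite[Lemma 1]{Beame}}]\label{lem:switch}
Let $F$ be an unsatisfiable $k$-CNF on $n$ variables, and let $f\le n/(14k)$.
Choose a set $S$ of $f$ variables and an assignment $y$ to the others uniformly
at random. With probability at least $1-2^{-t}$ there is a decision tree on
$S$, of depth less than $t$, such that each of its paths together with $y$
falsifies a clause of $F$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}, part 1]
Put $f=\lfloor n/(14k)\rfloor$ and $t=\lfloor f/10\rfloor$. If $t=0$,
exhaustive search already meets the bound, so assume $t\ge1$. Empty
conjunctions below are $1$, and empty disjunctions are $0$.

\textbf{Easy restrictions.}
Fix a set $S$ of $f$ variables. For each assignment $y$ to the other variables,
and each assignment $\xi$ to at most $t$ variables of $S$, define
\[
B(y,\xi)=\bigvee_{C\text{ falsified by }y\cup\xi}X_C\ \ \vee
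\bigvee_{i\in S\setminus\mathrm{dom}(\xi)}
\Big(B(y,\xi\cup\{i\mapsto0\})\wedge B(y,\xi\cup\{i\mapsto1\})\Big).
\]
The second disjunction is omitted when $\xi$ assigns $t$ variables. For each
$y$ there are at most $2^t\sum_{j\le t}\binom fj\le2^{0.57f}$ choices of $\xi$.
Write $B(y)=B(y,\emptyset)$. If $B(y)=1$, then no extension of $y$ satisfies
the input $F$. If the decision tree of Lemma~\ref{lem:switch} exists, then
$B(y)=1$.

Call $y$ \emph{hard} for $F$ if $B(y)=0$. Say that $S$ \emph{suits} an
unsatisfiable $F$ if at most $2^{n-f-t+1}$ assignments $y$ are hard. By
Lemma~\ref{lem:switch} and Markov's inequality, a random $S$ suits $F$ with
probability at least $1/2$. There are only $2^M$ inputs. So there is a list of
$M+1$ sets such that every unsatisfiable input is suited by one of them.

\textbf{Hard restrictions.}
Fix $S$ in this list, and distribute the assignments $y$ at random among
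$2^{n-f-t+2}$ buckets. If $S$ suits $F$, a given hard $y$ is the only hard
member of its bucket with probability at least $1/2$. So we can fix $M+n+1$
partitions into buckets such that, for every $F$ suited by $S$, each hard $y$
is isolated in this way by one of them.

For a bucket $Y$ and a literal $l$ on a variable outside $S$, let $B(Y,l)$ be
the conjunction of $B(y)$ over those $y\in Y$ that satisfy $l$. Define
\[
B(Y)=\bigwedge_{\tau\in\bits^S}\ \ \bigvee_{C\text{ not satisfied by }\tau}
\Big(X_C\wedge\bigwedge_{l\in C\text{ outside }S}B(Y,l)\Big).
\]

Suppose $B(Y)=1$. Take $y\in Y$ and $\tau\in\bits^S$, and let $C\in F$ witness
the disjunction for $\tau$. Either $y\cup\tau$ falsifies $C$, or $y$ satisfies
a literal of $C$ and hence $B(y)=1$. In both cases $y\cup\tau$ falsifies $F$.

Conversely, suppose that $F$ is unsatisfiable and that $y$ is the only hard
member of $Y$. For each $\tau$, pick $C\in F$ falsified by $y\cup\tau$. A
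member of $Y$ that satisfies a literal of $C$ differs from $y$, and so is not
hard. Hence $B(Y)=1$.

It follows that
\[
\Unsat_\mcC=\bigvee_S\ \bigwedge_y\Big(B(y)\vee\bigvee_{Y\ni y}B(Y)\Big),
\]
where $S$ ranges over the list and $Y$ over the buckets of the partitions
chosen for $S$. Up to a factor $(M+n)^{O(1)}$, the size of this circuit is
\[
2^{n-f}\,2^{0.57f}+2^{n-f-t}\,2^f=O\big(2^{n-n/(140k)}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}, part 2]
We apply Schuler's width reduction~\cite{Schuler,CIP} to the fixed family
$\mcC$. Choose $k=O(\log c)$ with $4c\,2^{-k/2}\le1/(280k)$. While some clause
$C$ has more than $k$ literals, let $C'$ consist of its first $k$ literals, and
branch as follows.
\begin{itemize}
\item In the left branch, replace $C$ by $C'$ and set the corresponding input
bit to $1$.
\item In the right branch, set the literals of $C'$ to false and simplify all
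clauses.
\end{itemize}
An assignment that satisfies $C'$ is unaffected by whether $C$ is present. So a
formula is unsatisfiable if and only if it is unsatisfiable in both branches.
The branching does not depend on the input. Thus $\Unsat_\mcC$ is the
conjunction of the functions at the leaves, to which part~1 applies.

A path has at most $M$ left steps. So at most $\binom{M+i}{i}$ leaves are
reached by exactly $i$ right steps, and each of them has $n-ki$ variables. Up
to a factor $(M+n)^{O(1)}$, the total size is at most
\[
2^{(1-\frac1{140k})n}\sum_{i\ge0}\binom{M+i}{i}2^{-ki/2}
=2^{(1-\frac1{140k})n}\big(1-2^{-k/2}\big)^{-(M+1)}
\le2^{(1-\frac1{280k})n}.
\]
The last step uses $1-x\ge4^{-x}$ for $0\le x\le1/2$, and $M+1\le2cn$.
\end{proof}

\end{document}
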